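# A short proof of the sharp local Bernstein inequalities for Laplace eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Balc'h proved local $L^p$ Bernstein inequalities for Laplace eigenfunctions with a loss of $\lambda^\varepsilon$. We give a much shorter proof, which also removes the loss and so yields the inequality conjectured by Donnelly and Fefferman. It uses a single Carleman estimate, whose weight has a pole on the boundary of the ball. The same proof covers elliptic equations with Lipschitz coefficients.

## 1. Introduction

Let $d\ge2$. For a function $u$, a number $N>0$ and concentric balls $B_r$, consider the inequalities

$$\|u\|_{L^p(B_{r(1+2/N)}\setminus B_r)}\le C\,\|u\|_{L^p(B_{r(1+1/N)}\setminus B_r)},\tag{1}$$

$$\|u\|_{L^p(B_{r(1+1/N)})}\le C\,\|u\|_{L^p(B_r)},\tag{2}$$

$$\|\nabla u\|_{L^p(B_r)}\le C\,\frac Nr\,\|u\|_{L^p(B_r)}.\tag{3}$$

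**Theorem 1.** *Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $d$ without boundary. There are $r_0,C>0$, depending only on $(M,g)$, with the following property. If $-\Delta_gu=\lambda u$ on $M$ with $\lambda>0$, then (1)–(3) hold with $N=\sqrt\lambda$, for geodesic balls with any centre, all $0<r<r_0$ and all $1\le p\le\infty$.*

**Theorem 2.** *Let $A$ be a symmetric, uniformly elliptic, Lipschitz matrix on $B_2\subset\mathbb R^d$. There are $r_0,C>0$, depending only on $d$ and the ellipticity and Lipschitz constants, with the following property. If $u$ is a bounded weak solution of $\operatorname{div}(A\nabla u)=0$ in $B_2$ and*
$$\sup_{B_2}|u|\le e^N\sup_{B_1}|u|,\qquad N\ge2,$$
*then (1)–(3) hold for balls centred at $0$, all $0<r<r_0$ and all $1\le p\le\infty$.*

Functions are real valued. For complex eigenfunctions, take real and imaginary parts.

### Previous results

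Donnelly and Fefferman [DF90] proved (2) and (3) for eigenfunctions when $p=2$. For $p=\infty$ they obtained (3) with a dimensional power of $\lambda$, and conjectured that $\sqrt\lambda$ suffices. Dong [Do] proved the conjecture on surfaces for $r\lesssim\lambda^{-1/4}$. Decio and Malinnikova [DM] extended this to $r\lesssim1/\log\lambda$. In every dimension they proved it up to logarithms for $r\lesssim\lambda^{-1/2}$.

The best general results are the main theorems of Le Balc'h [LB, Theorems 1.6 and 1.9]. They are Theorems 1 and 2 with $C$ replaced by $C_{p,\varepsilon}N^\varepsilon$. He notes that his method reduces the loss to a power of $\log N$ and can be iterated.

Decio, Malinnikova and Nazarov have announced the sharp forms of (2) and (3), as reported in [LB]. Their work was described as in progress in January 2026 [De]. I know of no publicly available proof and have not seen their argument.

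### What is new

The proof in [LB] uses two Carleman estimates to get an $L^2$ bound, and then polynomial $L^p$ bounds on shells of two widths. It improves these by covering a shell with small balls, applying Carleman estimates on each, absorbing two families of cut-off errors, and running a $W^{2,q}$ bootstrap.

We replace all of this by one Carleman estimate, proved by integration by parts and applied with one radial cut-off. The outcome is a pointwise bound (Proposition 4), and Young's inequality gives all $p$ at once. The two theorems have the same proof. There is no loss, even in the shell inequality (1), which is not part of the announcement reported in [LB].

The idea is as follows. Rescale to $r=1$ and let $s=|x|-1$. To localize at a point $y$ of the unit sphere, multiply the Carleman weight by $|x-y|^{-(2d+1)}$. Since $|x-y|\ge s$, this costs an error of size $s^{-2}$ in the energy estimate. A further factor $s^{-L}$ adds convexity of size $Ls^{-2}$, which absorbs that error when $L$ is a large constant. The factor $s^{-L}$ causes no loss, because it varies by a bounded ratio in the region $s\approx 1/N$.

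Cutting off next to the sphere and absorbing the distant error by a doubling bound is the scheme of [DF90]. Rellich's multiplier and the use of convex weights to absorb errors are classical.

### Classical facts used

In Sections 2 and 3, $0<h\le1$ and $P=\operatorname{div}(A\nabla\,\cdot\,)+V$ on $B_2\subset\mathbb R^d$. Here $A$ is symmetric, $A$ and $V$ are Lipschitz, and

$$\Lambda^{-1}I\le A\le\Lambda I,\qquad|\nabla A|\le\Lambda,\qquad|V|+|\nabla V|\le\Lambda h^{-2}.\tag{4}$$

We use two facts from the literature, and nothing from [LB] or [DF90].

**Interior estimate.** A weak solution of $Pu=0$ belongs to $H^2_{\rm loc}\cap C^1$, and

$$|u(z)|+h|\nabla u(z)|\le C(d,\Lambda)\,h^{-d}\int_{B(z,h/4)}|u|,\qquad|z|\le\tfrac32.\tag{5}$$

After rescaling $B(z,h/4)$ to the unit ball, the coefficients have bounds independent of $h$. So this is local boundedness [HL, Theorem 4.1] together with interior regularity [GT, Theorem 8.8 and §8.11].

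**Doubling.** In the setting of either theorem, there are $\rho_0,C>0$, depending only on the data listed there, such that

$$\sup_{B_{2\rho}}|u|\le e^{CN}\sup_{B_\rho}|u|,\qquad0<\rho\le\rho_0.\tag{6}$$

For eigenfunctions the centre is arbitrary, and this is [DF88, Theorem 4.2]; see also [LM, §2.4]. In Theorem 2 the centre is $0$, and (6) is the standard consequence of the frequency monotonicity of Garofalo and Lin [GL]. Namely, the three-ball inequality [LM, §2.2] gives (6) at a fixed radius, and almost monotonicity of the doubling index [LM, §2.3] passes it to smaller radii.

Doubling by itself gives (2) only with a constant $e^{CN}$. We need it solely to discard an exponentially small error.

## 2. A Carleman estimate with a pole on the sphere

Write $s=s(x)=|x|-1$. For $L\ge2$, $\alpha\ge1/h$ and $|y|=1$, put

$$\Omega=\Big\{\frac L\alpha<s<\frac1L\Big\},\qquad
\psi(x)=\alpha\Big(2s-\frac{Ls^2}2\Big)+L\log s+(2d+1)\log|x-y|.$$

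**Lemma 3.** *There is $L=L(d,\Lambda)\ge2$ such that, for all $\alpha\ge1/h$, all $|y|=1$ and all $f\in H^2$ with compact support in $\Omega$,*

$$\alpha\,\|s^{-1}e^{-\psi}f\|_2\le\|e^{-\psi}Pf\|_2.$$

*Proof.* In this proof all constants, including those in $O(\cdot)$, depend only on $d$ and $\Lambda$, and **not on $L$**. We may assume that $f$ is smooth, and that $\Omega\neq\emptyset$, so that $\alpha>L^2$.

Let $\tau$ be the derivative in $s$ of the first two terms of $\psi$, and let $\kappa=-\tau'$:

$$\tau=\alpha(2-Ls)+L/s,\qquad\kappa=L(\alpha+s^{-2}).$$

On $\Omega$ we have $1\le1/s\le\alpha/L$, and hence

$$\alpha\le\tau\le3\alpha,\qquad\kappa\le2\alpha^2/L\le\alpha^2,\qquad|\kappa'|\le2\kappa/s\le\alpha\kappa.\tag{7}$$

Set $X=A\nabla s$ and $a=X\cdot\nabla s\ge\Lambda^{-1}$. Both $X$ and $a$, and their first derivatives, are $O(1)$ on $\Omega$. Put

$$v=e^{-\psi}f,\qquad Xv=X\cdot\nabla v,\qquad E=|\nabla v|^2+\alpha^2v^2.$$

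*Conjugation.* We have

$$e^{-\psi}Pf=\operatorname{div}(A\nabla v)+2A\nabla\psi\cdot\nabla v+\big(A\nabla\psi\cdot\nabla\psi+\operatorname{div}(A\nabla\psi)+V\big)v.$$

Since $|x-y|\ge s$, the first and second derivatives of $\log|x-y|$ are $O(s^{-1})$ and $O(s^{-2})$. Thus $\nabla\psi=\tau\nabla s+O(1/s)$ and $\operatorname{div}(A\nabla\psi)=-a\kappa+O(\alpha/s)$. It follows that

$$e^{-\psi}Pf=Qv+O\big(s^{-1}\sqrt E\,\big),\tag{8}$$

where

$$Qv=\operatorname{div}(A\nabla v)+2\tau Xv+qv,\qquad q=a(\tau^2-\kappa)+V.$$

By (4) and (7), $|q|\le C\alpha^2$ and

$$-\operatorname{div}(qX)=a^2(2\tau\kappa+\kappa')+O(\alpha^2)\ge\Lambda^{-2}\alpha\kappa-C\alpha^2.\tag{9}$$

*Multiply $Qv$ by $2Xv$.* Integration by parts, with summation over repeated indices, gives Rellich's identity

$$2\int\operatorname{div}(A\nabla v)\,Xv
=\int\Big(\partial_k(X^kA^{ij})\,\partial_iv\,\partial_jv-2A^{ij}\,\partial_jX^k\,\partial_iv\,\partial_kv\Big)\ge-C\int|\nabla v|^2.$$

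Also $2\int qv\,Xv=-\int\operatorname{div}(qX)\,v^2$. So (9) yields

$$2\int Qv\,Xv\ge4\alpha\int(Xv)^2+\Lambda^{-2}\alpha\int\kappa v^2-C\int E.$$

Since $2\,Qv\,Xv\le4\alpha(Xv)^2+(Qv)^2/(4\alpha)$, we obtain

$$\alpha^2\int\kappa v^2\le C\int(Qv)^2+C\alpha\int E.\tag{10}$$

*Multiply $Qv$ by $\kappa v$.* Integration by parts gives

$$\int\kappa\,A\nabla v\cdot\nabla v=\int\Big(-\kappa v\,Qv+(2\tau\kappa-\kappa')\,v\,Xv+\kappa qv^2\Big).$$

By (7), the integrand on the right is at most $(Qv)^2+C\alpha\kappa|v||\nabla v|+C\alpha^2\kappa v^2$. Ellipticity and Cauchy–Schwarz give

$$\int\kappa|\nabla v|^2\le C\int(Qv)^2+C\alpha^2\int\kappa v^2.\tag{11}$$

*Choice of $L$.* Combining (10), (11) and (8), we find $C_1=C_1(d,\Lambda)\ge1$ such that

$$L\int(\alpha+s^{-2})E=\int\kappa E\le C_1\|e^{-\psi}Pf\|_2^2+C_1\int(\alpha+s^{-2})E.$$

Take $L=2C_1$. Then $\int(\alpha+s^{-2})E\le\|e^{-\psi}Pf\|_2^2$, which implies the claim. ∎

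## 3. A pointwise bound

Fix $L$ as in Lemma 3, and let $\delta=1/(8L)$.

**Proposition 4.** *For every $D\ge0$ there are $h_0,C>0$, depending only on $d,\Lambda,D$, with the following property. Let $h\le h_0$, let $Pu=0$ in $B_2$, and suppose that*

$$S:=\sup_{B_2}|u|\le e^{D/h}|u(z_0)|\quad\text{for some }z_0\text{ with }\delta\le s(z_0)\le2\delta.\tag{12}$$

*Then, for every $z$ with $h\le s(z)\le3h$,*

$$|u(z)|\le C\,G(z),\qquad G(z):=h^{-d}\int_{\{0<s<h\}}\Big(1+\frac{|x-z|}h\Big)^{-d-1}|u(x)|\,dx.\tag{13}$$

*Consequently, for all $1\le p\le\infty$,*

$$\|u\|_{L^p(\{h<s<3h\})}\le C\,\|u\|_{L^p(\{0<s<h\})}.\tag{14}$$

*Proof.* The kernel $h^{-d}(1+|x|/h)^{-d-1}$ has finite $L^1(\mathbb R^d)$ norm independent of $h$. So (14) follows from (13) by Young's inequality.

To prove (13), assume $h\le\delta$ and fix $z$. Constants $c,C>0$ now depend on $d,\Lambda,D$. We use Lemma 3 with

$$y=\frac z{|z|},\qquad\alpha=\frac{D+1}{\delta h}.$$

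Then $\Omega\supset\{h/8<s<8\delta\}$. Normalize the weight as

$$W=h^{L+2d+1}e^{-\psi}=e^{-\alpha\theta}\Big(\frac hs\Big)^L\Big(\frac h{|x-y|}\Big)^{2d+1},$$

where $\theta=2s-Ls^2/2$ satisfies $\frac32s\le\theta\le2s$ on $\Omega$.

Choose a smooth radial cut-off $\chi$, supported in $\{h/4\le s\le6\delta\}$ and equal to $1$ on $\{h/2\le s\le5\delta\}$, with $h|\nabla\chi|+h^2|\nabla^2\chi|\le C$. Since $\alpha\ge1/h$, Lemma 3 gives

$$J:=\|(h/s)\,W\chi u\|_2\le h^2\|W\,P(\chi u)\|_2.$$

The function $P(\chi u)=2A\nabla\chi\cdot\nabla u+u\operatorname{div}(A\nabla\chi)$ is supported in two layers, and $h^2|P(\chi u)|\le C(|u|+h|\nabla u|)$.

*The inner layer $h/4\le s(x)\le h/2$.* Here $B(x,h/4)\subset\{0<s<h\}$ and $|x-y|\ge h/4$. As $|y-z|\le3h$, every $x'\in B(x,h/4)$ satisfies $h+|x'-z|\le18|x-y|$. So (5) gives

$$|u(x)|+h|\nabla u(x)|\le C\Big(\frac{|x-y|}h\Big)^{d+1}G(z).$$

Therefore $h^2W|P(\chi u)|\le C(h/|x-y|)^d\,G(z)$ on this layer. The $L^2$ norm of the right side over $\{|x-y|\ge h/4\}$ is $Ch^{d/2}G(z)$.

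*The outer layer $5\delta\le s\le6\delta$.* Here $W\le e^{-7\alpha\delta}$, and $|u|+h|\nabla u|\le CS$ by (5).

Adding the two contributions,

$$J\le Ch^{d/2}G(z)+Ce^{-7\alpha\delta}S.\tag{15}$$

We now bound $J$ from below, first near $z_0$ and then near $z$. For $w\in\{z_0,z\}$ we have $\chi=1$ on $B(w,h/4)$. By (5) and Cauchy–Schwarz,

$$\|u\|_{L^2(B(w,h/4))}\ge ch^{d/2}|u(w)|.$$

On $B(z_0,h/4)$ we have $s\le3\delta$, so $(h/s)W\ge ch^{L+2d+2}e^{-6\alpha\delta}$. By (12) and the choice of $\alpha$,

$$J\ge c\,h^{L+3d+2}\,e^{-6\alpha\delta-D/h}S=c\,h^{L+3d+2}e^{1/h}\cdot e^{-7\alpha\delta}S.$$

The factor $h^{L+3d+2}e^{1/h}$ tends to infinity as $h\to0$. So for $h\le h_0(d,\Lambda,D)$ the last term of (15) is at most $J/2$, and $J\le Ch^{d/2}G(z)$.

On $B(z,h/4)$ we have $s\le|x-y|\le4h$, and $\alpha h$ is a constant, so $(h/s)W\ge c$. Hence $J\ge ch^{d/2}|u(z)|$. This proves (13). ∎

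## 4. Proof of Theorems 1 and 2

*Rescaling.* We check that $u$, rescaled from any sufficiently small radius $\rho$, satisfies (4) and (12) whenever $h\le\min(1,1/N)$. The constants $\Lambda$ and $D$ will depend only on the data.

In Theorem 1, use normal coordinates at the centre $x_0$ and put $u_\rho(x)=u(\exp_{x_0}(\rho x))$. Geodesic balls centred at $x_0$ become Euclidean balls, and $Pu_\rho=0$ with

$$A^{ij}(x)=\big(\sqrt{\det g}\;g^{ij}\big)(\rho x),\qquad V(x)=\lambda\rho^2\sqrt{\det g}\,(\rho x).$$

By compactness, (4) holds with $\Lambda=\Lambda(M,g)$, and the Riemannian and Euclidean volumes and gradients are uniformly comparable in these coordinates. Take a geodesic ball of radius $\delta\rho/2$ whose centre is at distance $(1+3\delta/2)\rho$ from $x_0$. It lies in the shell between the radii $(1+\delta)\rho$ and $(1+2\delta)\rho$. The concentric ball of radius $4\rho$ contains $B(x_0,2\rho)$. Applying (6) a total of $\lceil\log_2(8/\delta)\rceil$ times gives (12).

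In Theorem 2, put $u_\rho(x)=u(\rho x)$. Then (4) holds with the matrix $A(\rho x)$ and $V=0$. By the maximum principle there is $z_0$ with $s(z_0)=\delta$ and $|u_\rho(z_0)|\ge\sup_{B_1}|u_\rho|$. So (6) gives (12).

In both cases, after decreasing $\rho_0$, Proposition 4 applies to $u_\rho$ for all $\rho\le\rho_0$ and all $h\le\min(h_0,1/N)$.

*Proof of (1) and (2).* We have $N\ge N_1$, where $N_1^2$ is the first positive eigenvalue of $M$ in Theorem 1, and $N_1=2$ in Theorem 2. Fix an integer $m\ge1$ with $1/(mN_1)\le h_0$, and set

$$h=\frac1{mN},\qquad r_0=\rho_0e^{-2/N_1},\qquad\Sigma_j=B_{r(1+h)^{j+1}}\setminus B_{r(1+h)^j}.$$

Let $r<r_0$. Note that $(1+h)^2\le1+3h$ and $1+2/N\le(1+h)^{2m}\le e^{2/N_1}$. So (14), with $\rho=r(1+h)^j$, gives

$$\|u\|_{L^p(\Sigma_{j+1})}\le C\|u\|_{L^p(\Sigma_j)},\qquad-1\le j\le2m.$$

Since $m$ is fixed,

$$\|u\|_{L^p(B_{r(1+2/N)}\setminus B_r)}\le\sum_{j=0}^{2m-1}\|u\|_{L^p(\Sigma_j)}\le C\|u\|_{L^p(\Sigma_0)}\le C'\|u\|_{L^p(\Sigma_{-1})}.$$

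Now $\Sigma_0\subset B_{r(1+1/N)}\setminus B_r$ gives (1), and $\Sigma_{-1}\subset B_r$ gives (2).

*Proof of (3).* Apply (5) to $u_r$ and use Young's inequality. Scaling back and using (2),

$$\|\nabla u\|_{L^p(B_r)}\le\frac C{hr}\|u\|_{L^p(B_{r(1+h)})}\le C'\,\frac Nr\,\|u\|_{L^p(B_r)}.$$

No constant depends on $p$. This proves both theorems. ∎

## References

[De] S. Decio, seminar abstract, Isaac Newton Institute, Cambridge, 12 January 2026, www.maths.cam.ac.uk/research/node/42925.

[DM] S. Decio and E. Malinnikova, *On a Bernstein inequality for eigenfunctions*, arXiv:2208.10541.

[Do] R.-T. Dong, *A Bernstein type of inequality for eigenfunctions*, J. Differential Geom. 42 (1995), 23–29.

[DF88] H. Donnelly and C. Fefferman, *Nodal sets of eigenfunctions on Riemannian manifolds*, Invent. Math. 93 (1988), 161–183.

[DF90] H. Donnelly and C. Fefferman, *Growth and geometry of eigenfunctions of the Laplacian*, in Analysis and Partial Differential Equations, Lecture Notes in Pure and Appl. Math. 122, Dekker, 1990, 635–655.

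[GL] N. Garofalo and F.-H. Lin, *Monotonicity properties of variational integrals, $A_p$ weights and unique continuation*, Indiana Univ. Math. J. 35 (1986), 245–268.

[GT] D. Gilbarg and N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[HL] Q. Han and F.-H. Lin, *Elliptic Partial Differential Equations*, 2nd ed., Courant Lecture Notes 1, AMS, 2011.

[LB] K. Le Balc'h, *Almost sharp local Bernstein estimates for Laplace eigenfunctions on compact Riemannian manifolds*, arXiv:2406.16036.

[LM] A. Logunov and E. Malinnikova, *Lecture notes on quantitative unique continuation for solutions of second order elliptic equations*, arXiv:1903.10619.
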